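\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dx}{\,dx}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Fractional symmetric functions and sharp Hessian estimates]{Fractional elementary symmetric functions and\\ sharp Hessian estimates in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

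\begin{document}

\begin{abstract}
We prove the endpoint Pucci maximum principle in $\R^n$ for every $n\ge2$ and every real exponent $n/2<q\le n$, and we find its best constant on balls. The planar case, without the constant, is due to Memana, Trudinger and Yung. The weight in the estimate is dual to a fractional elementary symmetric function $S_q$, and we show that $S_q^{1/q}$ is elliptic and concave on a convex cone, as in G\aa rding's theory. The cone of coefficients cannot be enlarged, and the weight cannot be improved by more than a constant factor. We deduce a Lorentz space estimate at the critical exponents of Chen--Trudinger--Wang and Hung--Wu, and we find the optimal exponent for every rotation invariant, uniformly elliptic class of coefficients in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to extend the endpoint Pucci maximum principle of Memana, Trudinger and Yung \cite{MTY} from the plane to all dimensions, and to put it in sharp form.

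We begin with the operators involved. Let $\sigma_j$ be the elementary symmetric polynomials. For $x\in\R^m$, $s\in\R$ and $a>0$, put
\begin{equation}\label{eq:sigma}
\sigma_s(x;a)=\sum_{j=0}^m\frac{\sin\pi(s-j)}{\pi(s-j)}\,a^{s-j}\sigma_j(x).
\end{equation}
For integer $s$ this is $\sigma_s(x)$. Let $1\le q\le n$ and, throughout the paper, $k=\lfloor q\rfloor$. If $H\in\Sym(n)$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ with $\lambda_k>0$, define
\[
S_q(H)=\binom nq^{-1}\sigma_q(\lambda;\lambda_k),
\]
where binomial coefficients are defined by the Gamma function. Then $S_q$ is homogeneous of degree $q$ and $S_q(I)=1$. For $n=2$ it is the function of \cite{MTY}. For noninteger $q$ it is a positive multiple of the auxiliary function $Q_{n,k,q}$ introduced by Chen, Trudinger and Wang \cite{CTW}.

Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$ be the open G\aa rding cone, on which $\lambda_k>0$. Set
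\[
\Gamma_q=\{H\in\Gamma_k:S_q(H)>0\},\qquad
S_q^+=S_q\ \text{ on }\Gamma_q,\qquad S_q^+=0\ \text{ elsewhere}.
\]
The dual cone and the dual functional are
\[
\Gamma_q^*=\{A:\tr(AH)\ge0\text{ for all }H\in\Gamma_q\},\qquad
\rho_q^*(A)=\inf_{H\in\Gamma_q}\frac{\tr(AH)}{nS_q(H)^{1/q}}.
\]

Pucci \cite{Pucci} conjectured that, for coefficients in the class
\begin{equation}\label{eq:pucci}
\tr A=1,\qquad A\ge\delta I,
\end{equation}
the Aleksandrov estimate holds with $L^p$ in place of $L^n$ whenever $p>n/2$ and $p>n(1-(n-1)\delta)$. This was proved in the plane by Astala, Iwaniec and Martin \cite{AIM}, and recently in all dimensions in \cite{CTW} and by Hung and Wu \cite{HW}. The paper \cite{CTW} also finds the critical exponent for the class
\begin{equation}\label{eq:box}
\lambda I\le A\le\Lambda I.
\end{equation}
These results require $p$ to be strictly larger than the critical exponent of the class. Endpoint estimates, in which $A$ may approach $\partial\Gamma_q^*$ at the cost of the weight $\rho_q^*(A)$, were obtained for integer $q$ by Kuo and Trudinger \cite{KT} and for $n=2$ in \cite{MTY}. Our main result covers all $n$ and $q$. We write $\omega_n$ for the volume of the unit ball and
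\[
\beta=2-\frac nq .
\]

\begin{theorem}[Endpoint Pucci maximum principle]\label{thm:max}
Let $n\ge2$ and $n/2<q\le n$, and let $\Omega\subset B_R(0)$ be a nonempty open set. Let $A:\Omega\to\Gamma_q^*\setminus\{0\}$ be measurable, let $u\in W^{2,q}_{\loc}(\Omega)\cap C(\overline\Omega)$, and put $f=\tr(AD^2u)$. Then
\begin{equation}\label{eq:max}
u(x)\le\sup_{\partial\Omega}u+\frac{(R^2-|x|^2)^{\beta/2}}{n\beta\,\omega_n^{1/q}}
\left\|\frac{f^-}{\rho_q^*(A)}\right\|_{L^q(\Omega)}\qquad(x\in\Omega),
\end{equation}
with the convention $0/0=0$. For $\Omega=B_R(0)$ and $x=0$ the constant is best possible, even among coefficients in $\inte\Gamma_q^*$.
\end{theorem}

One may take $R\le\diam\Omega$ after a translation, so the case $n=2$ contains \cite[Theorem~1]{MTY}. The weight has an explicit lower bound. If $A>0$, $\tr A=1$ and $b:=1-(n-1)\lambda_{\min}(A)\le q/n$, then $A\in\Gamma_q^*$ and
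\begin{equation}\label{eq:explicit}
\rho_q^*(A)\ge b^{1/q}\left(\frac{q/n-b}{q-1}\right)^{1-1/q}.
\end{equation}
Thus Theorem~\ref{thm:max} contains Pucci's conjecture, with an explicit constant and with $\delta$ allowed to depend on $x$. For fixed $\delta$, the right side of \eqref{eq:explicit} also appears in the bound of \cite{HW} for adjoint solutions.

We deduce Theorem~\ref{thm:max} from the following inequality, in which $u$ is not assumed to be admissible.

\begin{theorem}[Sharp Sobolev estimate for $S_q$]\label{thm:sob}
Let $n,q,\Omega,u$ be as in Theorem~\ref{thm:max}, and suppose $u\ge0$ on $\partial\Omega$. Then
\[
-u(x)\le\frac{(R^2-|x|^2)^{\beta/2}}{\beta\,\omega_n^{1/q}}
\left(\int_{\{u<0\}}S_q^+(D^2u)\right)^{1/q}\qquad(x\in\Omega).
\]
For $\Omega=B_R(0)$ and $x=0$ the constant is best possible.
\end{theorem}

The bound \eqref{eq:explicit} rests on the next result, which is classical for integer $q$ \cite{CNS} and was proved for $n=2$ in \cite{MTY}.

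\begin{theorem}[Ellipticity and concavity]\label{thm:concave}
For $1\le q\le n$, the set $\Gamma_q$ is an open convex cone containing the positive definite matrices. On $\Gamma_q$ the function $S_q^{1/q}$ is concave and strictly increasing in each eigenvalue.
\end{theorem}

The cone and the weight in Theorem~\ref{thm:max} are also optimal. We call a set or a function of matrices \emph{invariant} if it is unchanged by orthogonal conjugation.

\begin{theorem}[Optimality of the cone and the weight]\label{thm:opt}
Let $n/2<q\le n$. Let $\K\supset\inte\Gamma_q^*$ and $\rho:\K\to(0,\infty)$ be invariant. Suppose that
\begin{equation}\label{eq:hyp}
\sup_{B_1}u\le C\left\|\frac{(\tr(AD^2u))^-}{\rho(A)}\right\|_{L^q(B_1)}
\end{equation}
for all $u\in C^\infty(\overline{B_1})$ vanishing on $\partial B_1$ and all measurable $A:B_1\to\K$ with countably many values. Then $\K\subset\Gamma_q^*$, and $\rho\le C'\rho_q^*$ on $\K$ for some constant $C'$.
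\end{theorem}

For uniformly elliptic coefficients the weight can be removed, even on $\partial\Gamma_q^*$, by passing to the Lorentz norm $\|f\|_{L^{q,1}}=\int_0^\infty|\{|f|>t\}|^{1/q}dt$.

\begin{theorem}[Uniformly elliptic classes]\label{thm:classes}
Let $n/2<q\le n$ and let $\K$ be a compact set of positive definite matrices. Consider the estimate
\begin{equation}\label{eq:X}
\sup_\Omega u\le\sup_{\partial\Omega}u+C(n,q,\K)\,R^\beta\,\|f^-\|_{X}
\end{equation}
for all $\Omega,u,f$ as in Theorem~\ref{thm:max} and all measurable $A:\Omega\to\K$.
\begin{enumerate}
\item[(a)] It holds with $X=L^q$ if $\K\subset\inte\Gamma_q^*$, and with $X=L^{q,1}$ if $\K\subset\Gamma_q^*$.
\item[(b)] Suppose that $\K$ is invariant. Suppose also that either $n\le3$, or $\K$ lies in the convex hull of its elements with at most two distinct eigenvalues. Then both conditions in \textup{(a)} are necessary. Moreover, if \eqref{eq:X} holds in $L^p$, with $p$ in place of $q$, for every $p>q$ close to $q$, then $\K\subset\Gamma_q^*$.
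\end{enumerate}
\end{theorem}

Part (b) applies to \eqref{eq:pucci} and \eqref{eq:box}. So for both classes the $L^{q,1}$ estimate holds at the critical exponent $q$ found in \cite{CTW,HW}, provided that it exceeds $n/2$. In $\R^3$, part (b) identifies the admissible exponents $q>3/2$ for every invariant class.

Two questions are left open. We do not determine the best constant when $\Omega$ is constrained by its diameter rather than its circumradius. Nor do we extend Theorem~\ref{thm:classes}(b) to all invariant classes when $n\ge4$.

In \cite{MTY} the analytic input is the planar local Burkholder inequality. Here it is replaced by the following quasiconvexity property.

\begin{theorem}[Burkholder principle for Hessians]\label{thm:qc}
Let $1\le q\le n$, let $B\subset\R^n$ be a ball, and let $H\in\Sym(n)$. For every $\varphi\in W^{2,q}_0(B)$,
\[
\int_BS_q^+(H+D^2\varphi)\dx\ge|B|\,S_q^+(H).
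\]
\end{theorem}

For integer $q$ this is due to \v Sver\'ak \cite{Sverak} and Faraco--Zhong \cite{FZ}. Guerra \cite{Guerra} used Morse theory to treat the Burkholder function on $\Sym(2)$. The closest result is the boundary integral inequality for $Q_{n,k,q}$ in \cite[Section~3]{CTW}, which concerns $k$-admissible functions vanishing on a sphere. Our proof uses the ingredients of that paper: the strong Morse inequalities, integration over shifts of the Hessian, an obstacle problem, and Lemma~\ref{lem:upper} below. The passage to a maximum principle is different. In \cite{CTW} it relies on a coercive term which disappears at the endpoint, whereas we compare $u$ directly with the fundamental solution of $S_q$.

Section~\ref{sec:alg} develops the algebra of $S_q$ and proves Theorem~\ref{thm:concave}. Section~\ref{sec:sob} derives Theorem~\ref{thm:sob} from Theorem~\ref{thm:qc}, and Section~\ref{sec:max} derives Theorems~\ref{thm:max} and~\ref{thm:classes}(a) from it. Theorem~\ref{thm:qc} is proved in Section~\ref{sec:qc}. Section~\ref{sec:opt} contains the proofs of Theorems~\ref{thm:opt} and~\ref{thm:classes}(b).

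\section{Fractional elementary symmetric functions}\label{sec:alg}

We use the same symbols for invariant objects on $\Sym(n)$ and for their restrictions to diagonal matrices, identified with $\R^n$. The $j$th largest entry of $x\in\R^m$ is $x_{(j)}$, with $x_{(j)}=+\infty$ for $j\le0$ and $x_{(j)}=-\infty$ for $j>m$. We write $x|i$ for $x$ with its $i$th entry deleted, $(1^m,y^r)$ for the vector with $m$ entries $1$ and $r$ entries $y$, and $\one=(1^n)$.

We recall the standard facts about $\Gamma_k$; see \cite{CNS}. It is a convex cone, stable under addition of nonnegative matrices, and $\sigma_k=0$ on its boundary. Deleting an entry maps $\Gamma_k$ into $\Gamma_{k-1}$. In particular $\lambda_{(k)}+\dots+\lambda_{(n)}>0$ on $\Gamma_k$.

\subsection{Basic identities}
For $x\in\R^m$, let $x'\in\R^{m-1}$ be the list of critical points of $\prod_i(t-x_i)$. It interlaces $x$, and $m\sigma_j(x')=(m-j)\sigma_j(x)$. Term by term, \eqref{eq:sigma} gives
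\begin{align}
\sigma_s(x;a)&=\sigma_s(x|i;a)+x_i\,\sigma_{s-1}(x|i;a),\label{eq:rec}\\
\partial_a\sigma_s(x;a)&=\frac{\sin\pi s}{\pi}\,a^{s-1}\prod_{i=1}^m\Bigl(1-\frac{x_i}a\Bigr),\label{eq:da}\\
m\,\sigma_s(x';a)&=(m-s)\,\sigma_s(x;a)+a\,\partial_a\sigma_s(x;a).\label{eq:der}
\end{align}
By \eqref{eq:da}, the derivative in $a$ vanishes when $a$ is an entry of $x$. Moreover, for $a>0$,
\begin{equation}\label{eq:sign}
(-1)^{\lfloor s\rfloor+i}\,\partial_a\sigma_s(x;a)\ge0\qquad\text{if }x_{(i+1)}\le a\le x_{(i)}.
\end{equation}
Induction on $m$ in \eqref{eq:der} gives $\sigma_s(1^m;1)=\binom ms$. Hence, by \eqref{eq:rec},
\begin{equation}\label{eq:two}
\sigma_q\bigl((1^m,y^r);1\bigr)=\sum_{l=0}^r\binom rl\binom m{q-l}y^l .
\end{equation}
In particular, for $M>0$ and $\mu\le M$,
\begin{equation}\label{eq:radial}
S_q(M,\dots,M,\mu)=M^{q-1}\Bigl(\frac qn\,\mu+\Bigl(1-\frac qn\Bigr)M\Bigr).
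\end{equation}

In the next two subsections $q$ is not an integer, so that $k<q<k+1\le n$. We put
\[
F(\lambda)=\sigma_q(\lambda;a),\qquad a=\lambda_{(k)}>0 .
\]

\subsection{Ellipticity}
The function $F$ is of class $C^2$, and for $i\ne j$
\begin{equation}\label{eq:derivs}
F_i=\sigma_{q-1}(\lambda|i;a),\qquad F_{ij}=\sigma_{q-2}(\lambda|ij;a),\qquad
F_{ii}=(\partial_a\sigma_{q-1})(\lambda|i;a)\ge0 .
\end{equation}
Indeed, $a$ is a Lipschitz function of $\lambda$ and $\partial_a\sigma_q(\lambda;a)=0$, which gives $F_i$. If $a$ is an entry of $\lambda|i$, the same argument applies to $F_i$ and gives $F_{ii}=0$. Otherwise $a=\lambda_i$ near the given point, and the chain rule applies. The resulting expressions are continuous, and the sign of $F_{ii}$ follows from \eqref{eq:sign}. By \eqref{eq:rec} we also have
\begin{equation}\label{eq:epd}
F_i-F_j=(\lambda_j-\lambda_i)F_{ij}.
\end{equation}

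The following bound is proved in \cite[Section~4]{CTW}. We give a shorter argument.

\begin{lemma}\label{lem:upper}
On $\Gamma_k$ we have $F\le C(n,q)\,\sigma_k^{q/k}$.
\end{lemma}

\begin{proof}
Let $x\in\Gamma_k\subset\R^m$ with $m\ge k+1$. Then $x'\in\Gamma_k$ and $0<x'_{(k)}\le x_{(k)}\le x'_{(k-1)}$. By \eqref{eq:der} and \eqref{eq:sign},
\[
\sigma_q(x;x_{(k)})=\frac m{m-q}\,\sigma_q(x';x_{(k)})\le\frac m{m-q}\,\sigma_q(x';x'_{(k)}).
\]
Iterating reduces the lemma to a vector $\nu\in\R^k$ with positive entries and $a=\min_i\nu_i$. There each term of \eqref{eq:sigma} is at most $Ca^{q-k}\sigma_k(\nu)\le C\sigma_k(\nu)^{q/k}$.
\end{proof}

It follows that $S_q^+$ is continuous on $\Sym(n)$ and $0\le S_q^+(H)\le C|H|^q$. It also follows that a path starting in $\Gamma_q$ cannot leave $\Gamma_k$ while $F$ stays above a positive constant.

\begin{lemma}\label{lem:ell}
On $\Gamma_q$ we have $F_i>0$ for all $i$, and $F_{ij}>0$ for $i\ne j$.
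\end{lemma}

\begin{proof}
The function $t\mapsto F(\lambda-t\e_i)$ is convex up to the finite time at which the ray leaves $\Gamma_k$. If $F_i(\lambda)\le0$, this function would be nondecreasing, contrary to Lemma~\ref{lem:upper}.

Put $x=\lambda|ij$. If $k=1$, then $a\ge x_{(1)}$. On $(a,\infty)$ the function $\sigma_{q-2}(x;\cdot)$ decreases strictly to $0$, so $F_{ij}>0$.

Let $k\ge2$ and $\lambda_i\ge\lambda_j$, and follow the ray $\lambda+t(\e_i-\e_j)$, $t\ge0$. It leaves $\Gamma_k$, since $\sigma_2\to-\infty$. At each point of the ray,
\[
a=\begin{cases}\min\{\lambda_j,x_{(k-2)}\}&\text{if }\lambda_j\ge x_{(k-1)},\\
\max\{\lambda_i,x_{(k)}\}&\text{if }\lambda_i\le x_{(k-1)},\\
x_{(k-1)}&\text{otherwise}.\end{cases}
\]
So $a$ moves monotonically towards $x_{(k-1)}$ inside $[x_{(k)},x_{(k-2)}]$. By \eqref{eq:sign}, $F_{ij}=\sigma_{q-2}(x;a)$ is nonincreasing along the ray. If it were initially nonpositive, \eqref{eq:epd} would make $F$ nondecreasing along the ray, again contrary to Lemma~\ref{lem:upper}.
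\end{proof}

Thus $\Gamma_q$ is stable under addition of nonnegative vectors. Since it contains $t\one$ for $t>0$, it contains the positive cone and is connected. Also $S_q^+$ is nondecreasing on $\Sym(n)$. On each coordinate line of $\R^n$ it vanishes up to some point and is convex afterwards, so it is separately convex and hence locally Lipschitz. All these properties hold for integer $q$ as well.

\subsection{Concavity}
For fixed $a$, the function $\sigma_q(\cdot;a)$ is a symmetric multi-affine polynomial. Convexity of level sets of such polynomials was studied by Lin \cite{Lin}, but here $a$ varies with $\lambda$. We reduce the problem to vectors with two distinct entries. A reduction of a similar kind is used for a different purpose in \cite{CTW}.

\begin{proof}[Proof of Theorem~\ref{thm:concave}]
Only convexity and concavity for noninteger $q$ remain to be proved. Call $\lambda\in\Gamma_q$ \emph{bad} if there is $\xi$ with $DF(\lambda)\cdot\xi=0$ and $D^2F(\lambda)[\xi,\xi]>0$.

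It is enough to show that no point is bad. By homogeneity, $F^{1/q}$ is then locally concave on $\Gamma_q$. On any segment contained in $\Gamma_q$ it is at least the smaller of its endpoint values. As $S_q^+$ is continuous, the pairs of points joined by such a segment form an open and closed subset of the connected set $\Gamma_q\times\Gamma_q$. So $\Gamma_q$ is convex and $F^{1/q}$ is concave. The statement for matrices follows because symmetric concave functions of the eigenvalues are concave functions of the matrix \cite{Davis}.

We argue by induction on $k$, for all $n\ge k+1$ at once. Suppose that bad points exist. Among those with $\lambda_{(k)}=1$, take one with the largest number $m$ of entries equal to $1$. Put $c=F(\lambda)$ and $r=n-m$.

\medskip
\emph{Step 1: moving two entries.}
Suppose that $\lambda$ has entries $s>t$, both different from $1$, and write $\lambda=(s,t,z)$. As long as neither $s$ nor $t$ reaches $1$, and $z$ is only slightly perturbed, $a$ depends on $z$ alone. By \eqref{eq:rec},
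\[
F-c=G(z)\bigl(XY-E(z)\bigr),\qquad X=s+b(z),\quad Y=t+b(z).
\]
Here $G=F_{st}>0$, and $G,b,E$ are $C^2$ because $F$ is. At $\lambda$ we have $GX=F_t>0$, $GY=F_s>0$ and $XY=E$.

Let $\xi=(\dot s,\dot t,\dot z)$, and let dots denote derivatives along the line in direction $\xi$. At a point with $XY=E$, the tangency condition is $\dot X/X+\dot Y/Y=\dot E/E$. Under this condition,
\[
\frac{\ddot F}{GE}=-\Bigl(\frac{\dot X}X\Bigr)^2-\Bigl(\frac{\dot Y}Y\Bigr)^2+\ddot b\,\frac{X+Y}E-(\log E)\,\ddot{}\ .
\]
For fixed $\dot z$, the maximum over the remaining components of $\xi$ is
\begin{equation}\label{eq:bad}
-\frac12\Bigl(\frac{\dot E}E\Bigr)^2-(\log E)\,\ddot{}+\ddot b\,\frac{X+Y}E .
\end{equation}
Fix $\dot z$ for which this is positive at $\lambda$. Keep $z$ fixed and move $(s,t)$ along the arc $XY=E$, $X\ge Y>0$, stopping if $s$ or $t$ reaches $1$. On the arc $F=c$, so the point stays in $\Gamma_q$. If we move so that $\ddot b\,(X+Y)$ does not decrease, the point stays bad by \eqref{eq:bad}. This includes the endpoint, since $F\in C^2$ and the maximizing $\xi$ varies continuously. By the choice of $m$, such a motion never makes $s$ or $t$ equal to $1$.

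We claim that $\ddot b\le0$. Otherwise we may move $s$ and $t$ apart for ever, so that $s\to\infty$ and $Y\to0$. Then $s>1$, and hence $k\ge2$. By \eqref{eq:derivs}, $F_s=GY>0$ is the function $F$ of order $q-1$ in the variables $(t,z)$, and $(t,z)\in\Gamma_{k-1}$. By the induction hypothesis, $\log G+\log Y$ is concave there. In the direction $(-\dot b,\dot z)$ this gives $(\log G)\,\ddot{}+\ddot b/Y\le0$, which is false for small $Y$. This proves the claim.

Hence the point stays bad when $s$ and $t$ are moved towards each other. In particular $s>1>t$ is impossible.

\medskip
\emph{Step 2: reduction to two values.}
By Step~1, the $r$ entries different from $1$ lie on the same side of $1$. If they are not all equal, monotonicity and continuity of $S_q^+$ give a number $y$ between their extremes such that $(1^m,y^r)\in\Gamma_q$ and $F(1^m,y^r)=c$. Unless all $r$ entries equal $y$, Lemma~\ref{lem:ell} shows that two of them satisfy $s>y>t$. Move these together until one of them equals $y$, and repeat. After at most $r$ moves we find that $(1^m,y^r)$ is bad.

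At this point $D^2F$ is invariant under permutations within each of the two blocks. Vectors with zero sum on each block are tangent, and they are $D^2F$-orthogonal to the vectors that are constant on each block. On the former, $D^2F\le0$, because $F_{ii}=0$ and $F_{ij}>0$ in any block of size at least two. So $\xi$ can be taken constant on each block. Then $r\ge1$, and by homogeneity $(\phi^{1/q})''>0$ at the given $y$, where $\phi(y)=F(1^m,y^r)$.

\medskip
\emph{Step 3: two values.}
Let $J$ be the interval of all $y$ on the same side of $1$ for which $(1^m,y^r)\in\Gamma_q$. Either $r\le k-1$ and $J=(1,\infty)$, or $m\ge k$ and $J=(y_0,1)$. On $J$, $\phi$ is the polynomial \eqref{eq:two}. In the second case $y_0<0$, since $\phi(0)=\binom mq>0$.

Let $P$ and $Q$ be the values of $F_i$ on the first and the second block, and put $\zeta=mP/(rQ)>0$. Since $\phi'=rQ$, Euler's identity gives $q\phi/\phi'=\zeta+y>0$. Therefore
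\[
(\phi^{1/q})''=-\frac{\phi^{1/q}\,\zeta'}{(\zeta+y)^2},\qquad
\zeta'=q-1-(\zeta+y)\frac{Q'}Q .
\]
We reach a contradiction by showing that $\zeta'>0$ on $J$. Euler's identity for $Q$ and \eqref{eq:epd} give $m(Q-P)/(1-y)+yQ'=(q-1)Q$. Hence
\[
y(1-y)\zeta'=(\zeta+y)(m-r\zeta)-(q-1)(1-y)\zeta .
\]
At a zero of $\zeta'$ the right side vanishes, and differentiating the equation gives
\begin{equation}\label{eq:cross}
y(1-y)\zeta''=m-r\zeta+(q-1)\zeta=(q-1)\,\zeta\,\frac{1+\zeta}{\zeta+y}>0 .
\end{equation}
If $J=(y_0,1)$, then \eqref{eq:two} gives
\[
\zeta'(0)=(q-1)\Bigl(1-\frac{r-1}r\cdot\frac{m-q+1}{m-q+2}\Bigr)>0 .
\]
A first zero of $\zeta'$ to the right of $0$ would have $\zeta''\le0$, and a first zero to the left would have $\zeta''\ge0$. Both contradict \eqref{eq:cross}. If $J=(1,\infty)$, then $\deg\phi\le r<q$, so $\zeta'$ has a positive limit at infinity. A last zero of $\zeta'$ would have $\zeta''\ge0$, again contradicting \eqref{eq:cross}.
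\end{proof}

\subsection{The dual functional}
Let $1<q\le n$ and $H\in\Gamma_q$. Let $\mu$ be the least eigenvalue of $H$, let $M$ be the mean of the others, and put $Y=\frac qn\mu+(1-\frac qn)M$. Theorem~\ref{thm:concave} and symmetry show that $(M,\dots,M,\mu)\in\Gamma_q$. With \eqref{eq:radial} they give $Y>0$ and $S_q(H)\le M^{q-1}Y$.

Let $A>0$ have trace $T$ and least eigenvalue $\alpha$. Put $b=T-(n-1)\alpha$ and suppose that $nb\le qT$. Since $A-\alpha I\ge0$ has trace $b-\alpha$,
\begin{equation}\label{eq:young}
\tr(AH)\ge(n-1)\alpha M+b\mu=\frac1q\,(nbY)+\Bigl(1-\frac1q\Bigr)\frac{qT-nb}{q-1}\,M .
\end{equation}
The inequality between weighted arithmetic and geometric means now gives $A\in\Gamma_q^*$ and
\begin{equation}\label{eq:explicitT}
\rho_q^*(A)\ge b^{1/q}\Bigl(\frac{qT/n-b}{q-1}\Bigr)^{1-1/q}.
\end{equation}
This proves \eqref{eq:explicit}. It also shows that $I\in\inte\Gamma_q^*$ and $\rho_q^*(I)=1$. Hence the concave function $\rho_q^*$ is positive and continuous on $\inte\Gamma_q^*$.

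\section{Proof of Theorem~\ref{thm:sob} from Theorem~\ref{thm:qc}}\label{sec:sob}

Fix $x_0\in\Omega$ with $u(x_0)<0$. Put $d=(R^2-|x_0|^2)^{1/2}$ and choose $0<c<\beta|u(x_0)|d^{-\beta}$. For $0<\delta<R$, define on $B=B_{2R}(x_0)$
\[
w(x)=c\Bigl(W(|x-x_0|)-\frac{d^\beta}\beta+d^{\beta-2}x_0\cdot(x-x_0)\Bigr),\qquad
W(r)=\int_0^rs\,\max\{s,\delta\}^{-n/q}\,ds .
\]
Then $w\in C^{1,1}(\overline B)$, and $0<W(r)<r^\beta/\beta$ for $r>0$. On $\overline{B_R(0)}$ we have $|x-x_0|^2\le d^2-2x_0\cdot(x-x_0)$. By the concavity of $t^{\beta/2}$,
\[
\frac{|x-x_0|^\beta}\beta\le\frac{d^\beta}\beta-d^{\beta-2}x_0\cdot(x-x_0).
\]
Hence $w<0$ on $\overline\Omega$, and $\{u\le w\}$ is a compact subset of $\Omega\cap\{u<0\}$. Since $W\ge0$ and $u(x_0)<-cd^\beta/\beta$, we can fix $\delta$ so small that $B_\delta(x_0)\subset\{u<w\}$.

Outside $B_\delta(x_0)$, the eigenvalues of $D^2w$ are $c|x-x_0|^{-n/q}(1,\dots,1,1-n/q)$. So $S_q^+(D^2w)=0$ there, by \eqref{eq:radial}. On $\partial B$, $w$ agrees to first order with a quadratic polynomial $P$ whose Hessian is $H=c(2R)^{-n/q}I$. Note that $|B|S_q(H)=\omega_nc^q$.

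Let $\chi_\varepsilon$ be a smooth concave function which vanishes on $[0,\infty)$ and has slope $1$ on $(-\infty,-\varepsilon]$. Put $v=w+\chi_\varepsilon(u-w)$ in $\Omega$ and $v=w$ in $B\setminus\Omega$. Since $q>n/2$, we have $Du\in L^{2q}_{\loc}(\Omega)$. Therefore $v-P\in W^{2,q}_0(B)$, and
\[
D^2v\le\theta_\varepsilon D^2u+(1-\theta_\varepsilon)D^2w,\qquad\theta_\varepsilon=\chi_\varepsilon'(u-w)\in[0,1],
\]
where $\theta_\varepsilon=0$ outside $\{u<w\}$. Theorem~\ref{thm:qc} and the monotonicity of $S_q^+$ give
\[
\omega_nc^q\le\int_BS_q^+\bigl(\theta_\varepsilon D^2u+(1-\theta_\varepsilon)D^2w\bigr)\dx .
\]
As $\varepsilon\to0$, $\theta_\varepsilon$ tends to the indicator function of $\{u<w\}$. Off that set $S_q^+(D^2w)=0$, so dominated convergence yields
\[
\omega_nc^q\le\int_{\{u<w\}}S_q^+(D^2u)\dx\le\int_{\{u<0\}}S_q^+(D^2u)\dx .
\]
Letting $c\uparrow\beta|u(x_0)|d^{-\beta}$ proves the estimate.

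For sharpness we may take $R=1$. Let $u_\gamma=(|x|^\gamma-1)/\gamma$ with $\beta<\gamma\le2$. Then $u_\gamma\in W^{2,q}(B_1)$, and by \eqref{eq:radial}
\begin{equation}\label{eq:power}
S_q^+(D^2u_\gamma)=Y_\gamma|x|^{q(\gamma-2)},\qquad Y_\gamma=1+\frac qn(\gamma-2)\in(0,1].
\end{equation}
The integral of this function over $B_1$ is $\omega_n$, while $-u_\gamma(0)=1/\gamma\to1/\beta$ as $\gamma\downarrow\beta$. \qed

\section{Proofs of Theorems~\ref{thm:max} and~\ref{thm:classes}(a)}\label{sec:max}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Consider a point at which $H=-D^2u\in\Gamma_q$. Since $\Gamma_q$ is open and $A\ne0$, we have $f^-=\tr(AH)>0$ there. By the definition of $\rho_q^*$, it follows that
\[
S_q^+(-D^2u)^{1/q}\le\frac{f^-}{n\rho_q^*(A)}\qquad\text{a.e. in }\Omega .
\]
Now apply Theorem~\ref{thm:sob} to $\sup_{\partial\Omega}u-u$.

For sharpness take $u=-u_\gamma$ on $B_1$. Let $A$ have radial eigenvalue $b=1$ and equal tangential eigenvalues, chosen so that its trace satisfies $qT=n+n(q-1)Y_\gamma$. The tangential eigenvalue lies in $(0,1]$ and $nb<qT$, so $A\in\inte\Gamma_q^*$. Equality holds in \eqref{eq:young} for $H=D^2u_\gamma$, which gives $f^-=nY_\gamma|x|^{\gamma-2}$. Also $\rho_q^*(A)\ge Y_\gamma^{1-1/q}$ by \eqref{eq:explicitT}. Thus the norm in \eqref{eq:max} is at most $n\omega_n^{1/q}$, while $u(0)=1/\gamma$. Let $\gamma\downarrow\beta$.
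\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}\textup{(a)}]
If $\K\subset\inte\Gamma_q^*$, then $\rho_q^*$ has a positive minimum on $\K$, and Theorem~\ref{thm:max} applies. Now let $\K\subset\Gamma_q^*$. By scaling we may take $R=1$.

Put $\M(H)=\min_{A\in\K}\tr(AH)$. We first show that
\begin{equation}\label{eq:lip}
S_q^+(H)\le C|H|^{q-1}\M(H)^+ .
\end{equation}
Let $H\in\Gamma_q$ with $|H|=1$, let $A$ attain $\M(H)$, and put $t=\M(H)/\tr A\in(0,1]$. Then $\tr(A(H-tI))=0$, so $S_q^+(H-tI)=0$. Since $S_q^+$ is locally Lipschitz, \eqref{eq:lip} follows.

The operator $\M$ is concave and uniformly elliptic. We use the global $W^{2,s}$ theory for such operators \cite{Winter}, with $s=2n$. For every measurable $E\subset B_1$ it gives $v_E\in W^{2,s}(B_1)$ with
\[
\M(D^2v_E)=\one_E\ \text{ a.e.},\qquad v_E=0\ \text{ on }\partial B_1,\qquad\|v_E\|_{W^{2,s}}\le C|E|^{1/s}.
\]
By the maximum principle $v_E\le0$. H\"older's inequality, followed by Theorem~\ref{thm:sob} and \eqref{eq:lip}, gives
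\begin{equation}\label{eq:barrier}
\|D^2v_E\|_{L^q(E)}\le C|E|^{1/q},\qquad
\|v_E\|_\infty^q\le C\int_E|D^2v_E|^{q-1}\dx\le C|E| .
\end{equation}

Let $E_j=\{f^->2^j\}$ and $N=\sum_{j\in\mathbb Z}2^j|E_j|^{1/q}\le2\|f^-\|_{L^{q,1}}$, which we may assume finite. The series $V_J=\sum_{j\le J}2^jv_{E_j}$ converges in $W^{2,s}$. Since $E_J\subset E_j$ for $j\le J$, \eqref{eq:barrier} gives
\[
-CN\le V_J\le0,\qquad\|D^2V_J\|_{L^q(E_J)}\le CN .
\]
Moreover $\tr(AD^2V_J)\ge\sum_{j\le J}2^j\one_{E_j}$, which is at least $f^-$ outside $E_J$.

Fix $b>\sup_{\partial\Omega}u$ and put $U=b-u-V_J$. Then $\M(D^2U)\le f^-\one_{E_J}$, and $\{U<0\}$ lies in the compact set $\Omega'=\{u\ge b\}\subset\Omega$. Theorem~\ref{thm:sob}, \eqref{eq:lip} and H\"older's inequality give
\[
(\sup U^-)^q\le C\bigl(\|D^2u\|_{L^q(\Omega')}+CN\bigr)^{q-1}\|f^-\|_{L^q(E_J)} .
\]
The right side tends to $0$ as $J\to\infty$. Hence $u\le b+CN$, which proves the estimate.
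\end{proof}

\begin{remark}
Consider the class \eqref{eq:pucci} with $q=n(1-(n-1)\delta)>n/2$, and take $A=\delta I+(1-n\delta)\,x\otimes x/|x|^2$. For radial $f$, the radial solution vanishing on $\partial B_1$ satisfies
\[
u(0)=-c\int_{B_1}f(y)\,(1-|y|^\beta)\,|y|^{n/q-n}\,dy,\qquad c>0 .
\]
The kernel lies in $L^{q',r'}$ only for $r'=\infty$, where primes denote conjugate exponents. So $L^{q,1}$ cannot be replaced by $L^{q,r}$ for any $r>1$.
\end{remark}

\section{Proof of Theorem~\ref{thm:qc}}\label{sec:qc}

We may assume that $H\in\Gamma_q$. By the continuity and growth of $S_q^+$, we may also assume that $\varphi\in C_c^\infty(B)$. We can then integrate $S_q^+(H+D^2\varphi)-S_q(H)$ over $\R^n$ instead of $B$.

\subsection{Admissible perturbations}
We first prove that
\begin{equation}\label{eq:adm}
\int_{\R^n}\bigl[S_q(H+D^2\psi)-S_q(H)\bigr]\dx\ge0
\quad\text{if }\psi\in C_c^\infty(\R^n)\text{ and }H+D^2\psi\in\Gamma_k .
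\end{equation}
Each $\sigma_j$ is a null Lagrangian, so equality holds when $q$ is an integer. Suppose it is not, and put $l=n-k$. For $X\in\Sym(n)$, let $L(X)=(-1)^l\det X$ if $X$ has at least $k$ positive eigenvalues, and $L(X)=0$ otherwise. We claim that for invertible $X$,
\begin{equation}\label{eq:morse}
\int_{\R^n}\bigl[L(X+D^2\psi)-L(X)\bigr]\dx\ge0 .
\end{equation}

For $p\in\R^n$, put $g^0(x)=\frac12Xx\cdot x-p\cdot x$ and $g=g^0+\psi$. Both gradients tend to infinity with $|x|$, so both functions satisfy the Palais--Smale condition. For almost every $p$, Sard's theorem shows that $g$ has finitely many critical points, all nondegenerate. Let $N_i(p)$ and $N_i^0(p)$ count the critical points of index $i$ of $g$ and $g^0$.

For large $T$, the pairs $(\{g\le T\},\{g\le-T\})$ and $(\{g^0\le T\},\{g^0\le-T\})$ coincide, and all critical values lie in $(-T,T)$. Since $g^0$ has a single critical point, the Betti numbers of this pair are the $N_i^0(p)$. The strong Morse inequalities \cite[Chapter~I, \S4]{Chang} therefore state that
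\[
\sum_{i=0}^l(-1)^{l-i}\bigl(N_i(p)-N_i^0(p)\bigr)\ge0 .
\]
Critical points outside a ball containing the support of $\psi$ cancel in this sum. On invertible matrices of index $i\le l$ we have $L=(-1)^{l-i}|\det|$. Integrating in $p$ and using the area formula on that ball gives \eqref{eq:morse}.

Choose $\delta>0$ smaller than the infimum of $\lambda_k(H+D^2\psi)$. For every $K\in\Sym(n)$ with $\lambda_k(K)>\delta$, integration of \eqref{eq:da} gives
\[
\binom nqS_q(K)=\sigma_q(\lambda(K);\delta)+\frac{|\sin\pi q|}\pi\int_\delta^\infty t^{q-n-1}L(K-tI)\,dt .
\]
The first term is a linear combination of null Lagrangians. To the second we apply \eqref{eq:morse} with $X=H-tI$, which is invertible for all but finitely many $t$. For $K=H+D^2\psi$ the integrand is bounded and vanishes for large $t$, so Fubini's theorem proves \eqref{eq:adm}.

\subsection{The admissible envelope}
Let $\mathcal A$ be the set of continuous functions $z\le\varphi$ on $\R^n$ such that $\tr(A(H+D^2z))\ge0$ in the sense of distributions for every positive definite $A\in\Gamma_k^*$. For $z\in C^{1,1}$ this means that $H+D^2z\in\overline{\Gamma_k}$ a.e. Each of the conditions says that a certain function is subharmonic in suitable linear coordinates. So they are local, and they are preserved by finite maxima, translations, averages and locally uniform limits.

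Let $0\le\eta\in C_c^\infty(\R^n)$ equal $1$ near $0$. Since $\Gamma_k$ is open, $\mathcal A$ contains $-\|\varphi\|_\infty\,\eta(x/r)$ for large $r$. Thus $\psi=\sup\mathcal A$ has compact support. If $z\in\mathcal A$, then $z(\cdot+h)-\|D\varphi\|_\infty|h|\in\mathcal A$, so $\psi$ is Lipschitz. Since $\mathcal A$ is directed, Dini's theorem gives $\psi\in\mathcal A$.

With $C$ depending on $\|D^2\varphi\|_\infty$, the function $\frac12(\psi(\cdot+h)+\psi(\cdot-h))-C|h|^2$ belongs to $\mathcal A$. Hence $\psi$ is semiconcave. Together with $\Delta\psi\ge-\tr H$, this shows that $\psi\in C^{1,1}$.

Let $x_0$ be a point of twice differentiability of $\psi$ with $\psi(x_0)<\varphi(x_0)$. Then $H+D^2\psi(x_0)\notin\Gamma_k$. Indeed, suppose otherwise, and add $\varepsilon(r^2/2-|x-x_0|^2)$ to the second order Taylor polynomial of $\psi$ at $x_0$. For small $\varepsilon$ and then small $r$, the maximum of this polynomial and $\psi$ in $B_r(x_0)$, extended by $\psi$, belongs to $\mathcal A$ and exceeds $\psi$ at $x_0$. This is impossible.

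On the set $\{\psi=\varphi\}$ we have $D^2\psi=D^2\varphi$ a.e. Therefore
\begin{equation}\label{eq:env}
S_q^+(H+D^2\psi)\le S_q^+(H+D^2\varphi)\qquad\text{a.e. in }\R^n .
\end{equation}
Finally, let $\psi_\varepsilon$ be $(1-\varepsilon)$ times a mollification of $\psi$ at scale $\varepsilon$. Convexity of $\Gamma_k$ gives $H+D^2\psi_\varepsilon\in\Gamma_k$. By \eqref{eq:adm} and $S_q\le S_q^+$,
\[
\int_{\R^n}\bigl[S_q^+(H+D^2\psi_\varepsilon)-S_q(H)\bigr]\dx\ge0 .
\]
Let $\varepsilon\to0$ by bounded convergence, and use \eqref{eq:env}. This proves Theorem~\ref{thm:qc}. \qed

\section{Optimality of the cone and the weight}\label{sec:opt}

\subsection{An extremal property of \texorpdfstring{$S_q$}{Sq}}
The next lemma is modelled on the extremality of the Burkholder function among rank-one convex functions \cite{Iwaniec}. Its case (ii) corresponds to the laminates used in \cite{CTW} for the class \eqref{eq:box}.

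\begin{lemma}\label{lem:ext}
Let $1<q\le n$. Let $\Phi:\R^n\to[0,\infty)$ be symmetric, separately convex and positively homogeneous of degree $q$, with $\Phi(\one)=1$. Let $\lambda\in\Gamma_q$. Then $\Phi(\lambda)\ge S_q(\lambda)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\Phi=0$ outside $\Gamma_q$;
\item[(ii)] $\lambda$ has a negative entry and only two distinct entries;
\item[(iii)] $\lambda$ has a negative entry and $n=3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\lambda_{(k)}=1$. Call a segment parallel to a coordinate axis \emph{flat} if $S_q$ is affine on it. This is so if the $k$th largest entry equals $1$ along the segment, and it is always so for integer $q$. All segments used below are flat for one of these reasons.

Let $x\in\Gamma_q$ have nonzero entries, and let $\varepsilon=\pm1$. For each $i$, let $x^i=x-\varepsilon s_ix_i\e_i$ with $s_i>0$ and $[x,x^i]$ flat. Then for every constant $\kappa$, the function $\Psi=\Phi-\kappa S_q$ satisfies
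\begin{equation}\label{eq:jump}
\varepsilon q\,\Psi(x)\ge\sum_{i=1}^n\frac{\Psi(x)-\Psi(x^i)}{s_i}.
\end{equation}
For $S_q$ in place of $\Psi$, equality holds by Euler's identity. For $\Phi$, pass from $x$ to $(1+\varepsilon h)x$ one coordinate at a time. By convexity, the $i$th increment divided by $h>0$ is at least the difference quotient over the adjacent segment of parameter length $s_i$. Sum over $i$ and let $h\to0$, using that $\Phi$ is continuous and homogeneous.

\medskip
\emph{Cases \textup{(ii)} and \textup{(iii)}.}
Let $y<0$ be the least entry of $\lambda$. We list finitely many points of $\Gamma_q$, called states, and choose the points $x^i$ for each of them. Points that differ by a permutation are identified.
\begin{itemize}
\item If $\lambda=(1^{n-r},y^r)$, the states are $(1^{n-j},y^j)$ for $0\le j<r$. Take $\varepsilon=1$, and change $1$ to $y$, or $y$ to $1$.
\item If $k=1$ and $\lambda=(1,s,y)$ with $s<1$, the states are $\one$ and $(1,1,y)$. Take $\varepsilon=1$. At $\one$ change $1$ to $y$. At $(1,1,y)$ change $1$ to $s$, or $y$ to $1$.
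\item If $k=2$ and $\lambda=(s,1,y)$ with $s>1$, the states are $\one$ and $(s,1,1)$. At $\one$ take $\varepsilon=-1$ and change $1$ to $s$. At $(s,1,1)$ take $\varepsilon=1$ and change $s$ to $1$, or $1$ to $y$.
\end{itemize}
In each case every $x^i$ is a state or $\lambda$, and $\lambda$ can be reached from every state. Let $\kappa\ge1$ be the maximum of $\Phi/S_q$ over the states and $\lambda$. If it is attained at a state $x$, then by \eqref{eq:jump} it is attained at every $x^i$. So it is attained at $\lambda$.

\medskip
\emph{Case \textup{(i)}.}
Take $\kappa=1$. We first show that $\Psi\le0$ at every $x\in\Gamma_q$ with $x_{(k)}=1$.

Suppose that all entries of $x$ are at least $1$, and use induction on the number $j\le k-1$ of entries larger than $1$. The case $j=0$ is the normalization. For $j\ge1$ take $\varepsilon=1$. Lower each entry larger than $1$ to $1$, and lower each entry equal to $1$ until $S_q$ vanishes. Then $\Psi(x^i)\le0$ for all $i$, and \eqref{eq:jump} gives $(\sum s_i^{-1}-q)\Psi(x)\le0$. The equality for $S_q$ shows that
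\[
\sum_is_i^{-1}-q=\sum_i\frac{S_q(x^i)}{s_iS_q(x)}>0 .
\]
Hence $\Psi(x)\le0$.

For general $x$, use induction on the number of entries smaller than $1$. Such an entry varies along a flat segment from a point where $S_q=\Phi=0$ to the point where it equals $1$. On this segment $\Psi$ is convex, and it is nonpositive at both ends. By homogeneity, $\Phi\le S_q$ throughout $\Gamma_q$.

Now suppose $\Psi(x)=0$ at some $x\in\Gamma_q$. On a coordinate line through $x$, the convex function $\Phi$ touches the differentiable function $S_q$ from below. So $\Phi$ lies above the tangent line of $S_q$, and $\Psi=0$ on every flat segment in $\Gamma_q$ starting at $x$. Order $\lambda$ decreasingly, and change the entries of $\one$ to those of $\lambda$ in that order. Each intermediate point dominates $\one$ or $\lambda$, and so lies in $\Gamma_q$. We conclude that $\Psi(\lambda)=0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:opt} and~\ref{thm:classes}(b)}
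Let $\K$ and $\rho$ be invariant and suppose that \eqref{eq:hyp} holds. Put
\[
g(H)=\inf_{A\in\K}\Bigl(\frac{(\tr(AH))^+}{\rho(A)}\Bigr)^q,\qquad
\Phi(H)=\inf_{\varphi\in C^\infty(\R^n/\mathbb Z^n)}\int_{[0,1]^n}g(H+D^2\varphi)\dx .
\]
The function $g$ is invariant, upper semicontinuous and homogeneous of degree $q$, and $0\le\Phi\le g$. By \cite[Proposition~3.4 and Example~3.10]{FM}, this envelope of an upper semicontinuous function is convex in every direction $e\otimes e$. So on diagonal matrices $\Phi$ is symmetric, separately convex, continuous and homogeneous of degree $q$.

We claim that $\Phi(I)>0$. By Lindel\"of's theorem, the infimum defining $g$ can be taken over a countable subset of $\K$. So \eqref{eq:hyp}, applied to $-u$, gives
\[
(u(0)^-)^q\le C^q\int_{B_1}g(D^2u)\dx
\]
for smooth $u$ vanishing on $\partial B_1$. Take $u=\frac12(|x|^2-1)+N^{-2}\eta(x)\varphi(Nx)$, where $\varphi$ is periodic, $\eta\in C_c^\infty(B_1)$, $0\le\eta\le1$ and $\eta=1$ on $B_r$. Letting $N\to\infty$ and then $r\to1$ gives $2^{-q}\le C^q\omega_n\Phi(I)$. Thus Lemma~\ref{lem:ext} applies to $\Phi/\Phi(I)$.

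\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Since $\K\supset\inte\Gamma_q^*$ and $\Gamma_q$ is convex, $g$ vanishes outside $\overline{\Gamma_q}$. By continuity, $\Phi$ vanishes on diagonal matrices outside $\Gamma_q$. Lemma~\ref{lem:ext}(i) and invariance give $g\ge\Phi(I)S_q$ on $\Gamma_q$. This says that
\[
\tr(AH)\ge\Phi(I)^{1/q}\rho(A)\,S_q(H)^{1/q}\qquad(A\in\K,\ H\in\Gamma_q),
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}\textup{(b)}]
Suppose that \eqref{eq:X} holds with $X=L^q$, and take $\rho=1$ above. Assume that some $A\in\K$ is not in $\inte\Gamma_q^*$. Then $\tr(AH)\le0$ for some nonzero $H\in\overline{\Gamma_q}$. We have $\tr H>0$, because $I\in\inte\Gamma_q^*$.

If $n\ne3$, we may choose $A$ with at most two distinct eigenvalues. By Theorem~\ref{thm:concave} we may then average $H$ over the orthogonal matrices commuting with $A$, so that $H$ too has at most two distinct eigenvalues.

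Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $H$. Since $A>0$, we have $\lambda_n<0$, and hence $\lambda_k>0$. For small $\varepsilon>0$, Lemma~\ref{lem:ext}(ii) or (iii) gives
\[
0<\Phi(I)\,S_q(\lambda+\varepsilon\one)\le g(H+\varepsilon I)\le C\varepsilon^q .
\]
As $q>1$, it follows that $S_q(\lambda)=0$ and $\sum_i\partial_iS_q(\lambda)=0$. These derivatives are nonnegative, so all of them vanish. Near $\lambda$ the function $S_q$ is affine in $\lambda_n$. Hence $\lambda+t\e_n\in\partial\Gamma_q$ for some $t>0$.

Let $\alpha\in\R^n\setminus\{0\}$ be nonnegative on the cone $\Gamma_q\subset\R^n$ and vanish at $\lambda+t\e_n$. Its entries are nonnegative, so $\alpha\cdot\lambda=0$ and $\alpha_n=0$. Testing $\alpha$ on $\lambda$ with the entries $j$ and $n$ interchanged gives $\alpha_j(\lambda_n-\lambda_j)\ge0$. So $\alpha_j=0$ unless $\lambda_j=\lambda_n<0$. This contradicts $\alpha\cdot\lambda=0$, and therefore $\K\subset\inte\Gamma_q^*$.

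For the remaining assertions we may assume $q<n$, since $\K\subset\inte\Gamma_n^*$ always. The argument just given used the estimate only for smooth functions on $B_1$. If this estimate holds in $L^p$ for all $p>q$ close to $q$, then $\K\subset\Gamma_p^*$ for these $p$. By continuity of \eqref{eq:sigma} in $s$, each $H\in\Gamma_q$ belongs to $\Gamma_p$ when $p>q$ is close enough to $q$. Hence $\K\subset\Gamma_q^*$. This applies in particular when \eqref{eq:X} holds with $X=L^{q,1}$, because $L^p(B_1)\subset L^{q,1}(B_1)$ for $p>q$.
\end{proof}

\end{document}
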